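# Rigid hyperfinite II₁ factors in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using Jensen's ♢, Farah and Hirshberg constructed a hyperfinite II₁ factor of density $\aleph_1$ that has trivial outer automorphism group and trivial fundamental group and is not isomorphic to its opposite. We construct such factors in ZFC, in every uncountable density, and classify all embeddings between their amplifications. We also realize every group as the outer automorphism group of a hyperfinite II₁ factor, and every subgroup of $\mathbb R_{>0}$ as the fundamental group of one.

## 1. Introduction

We call a II₁ factor *hyperfinite* if it is generated by an upward directed family of finite-dimensional $*$-subalgebras. Its *density* is the least cardinality of a $\|\cdot\|_2$-dense subset, and *separable* means of countable density. Embeddings are unital and normal. We write $\mathcal F(M)$ for the fundamental group.

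### Previous results

Widom [W] found nonisomorphic hyperfinite II₁ factors of equal density. Farah and Katsura [FK] found $2^\kappa$ of them in each uncountable density $\kappa$.

The strongest rigidity result known to me for this class is that of Farah and Hirshberg [FH]. Assuming $\diamondsuit_{\aleph_1}$, they construct a hyperfinite $M$ of density $\aleph_1$ with $\operatorname{Out}(M)=1$, $\mathcal F(M)=\{1\}$ and $M\not\cong M^{\mathrm{op}}$. They ask whether ZFC, or the Continuum Hypothesis (CH), suffices. Diamond was recently removed from the counterexample to Naimark's problem [T], a related question about C\*-algebras.

For *nonamenable* factors, arbitrary fundamental groups were obtained by Popa [P2], and trivial outer automorphism groups by Ioana, Peterson and Popa [IPP]. Nonamenable factors with only trivial embeddings into their amplifications are due to Deprez (unpublished) and Popa–Vaes [PV2]; see also [FIT].

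### New results

Theorems A, B and C are theorems of ZFC.

**Theorem A.** *Let $\kappa$ be an uncountable cardinal and $\Gamma$ a group with $|\Gamma|\le\kappa$. There are hyperfinite II₁ factors $M_Z$ of density $\kappa$, indexed by the subsets $Z\subset\kappa$, with the following properties.*

1. *$\operatorname{Out}(M_Z)\cong\Gamma$ and $\mathcal F(M_Z)=\{1\}$.*
2. *$M_Z^{\mathrm{op}}$ embeds in no amplification of any $M_{Z'}$. If $Z\ne Z'$, then $M_Z$ embeds in no amplification of $M_{Z'}$.*
3. *Every embedding $M_Z\to M_Z^t$ has $t\in\mathbb N$ and is unitarily conjugate to a direct sum of automorphisms.*
4. *Every II₁ subfactor of $M_Z$ has separable relative commutant. In particular, $M_Z$ is prime.*

The case $\kappa=\aleph_1$, $\Gamma=1$ removes ♢ from the existence theorem of [FH]. In that case every unital endomorphism is inner. The density $\aleph_1$ is the smallest possible, and $2^\kappa$ is the largest possible number of examples.

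Theorem A follows from a classification of embeddings. A *structure* is an uncountable set $V$ with a function $\chi:V\times V\to\mathbb N$. An embedding of structures is an injection preserving $\chi$.

**Theorem B.** *There is a functor $V\mapsto M(V)$, $\sigma\mapsto\theta_\sigma$, from structures and their embeddings to hyperfinite II₁ factors and their embeddings, such that $M(V)$ has density $|V|$ and the following hold.*

1. *Every embedding $M(V_1)\to M(V)^t$ has $t\in\mathbb N$ and is unitarily conjugate to $\theta_{\sigma_1}\oplus\dots\oplus\theta_{\sigma_t}$ for some embeddings $\sigma_l:V_1\to V$.*
2. *The $\theta_\sigma$ are irreducible and pairwise not unitarily conjugate.*
3. *There is no embedding $M(V_1)^{\mathrm{op}}\to M(V)^t$.*

**Theorem C.** *For every subgroup $\Sigma\le\mathbb R_{>0}$ and every uncountable $\kappa\ge|\Sigma|$, there is a hyperfinite II₁ factor $N$ of density $\kappa$ with $\mathcal F(N)=\Sigma$ and $N^{\mathrm{op}}\not\cong N^t$ for all $t>0$.*

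The theorem of [FH] also says that the ultrapowers of their factor over nonprincipal ultrafilters on $\mathbb N$ have full fundamental group. I do not claim this in ZFC. Under CH it holds for our factors of density $\aleph_1$ (Remark 6.1), so their entire statement follows from CH.

### Method and credit

The factors are twisted generalized Bernoulli crossed products by uncountable locally finite groups. The proof follows Popa's strategy for Bernoulli actions [P2], with nonseparable commutants in place of property (T). Uncountability as a source of rigidity goes back to [P1]. Unequal weights, twisting by a 2-cocycle, and encoding structures in Bernoulli actions are ideas from [PV1, PV2]. Theorem C uses Connes–Størmer shifts, as in [P2].

## 2. The construction

### A countable group

Let $\tilde\Lambda$ be the McLain group [Mc] of matrices $1+\sum_{a<b}x_{ab}\epsilon_{ab}$. Here the sums are finite, $a,b\in\mathbb Q\cap[0,1]$, $x_{ab}\in\mathbb F_3$, and the $\epsilon_{ab}$ are matrix units. This is a countable locally finite 3-group. It is perfect, since $[1+\epsilon_{ab},1+\epsilon_{bc}]=1+\epsilon_{ac}$.

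Its center is $1+\mathbb F_3\epsilon_{01}$. Indeed, if $x_{ab}\ne0$ and $b<1$, then $1+x$ does not commute with $1+\epsilon_{bd}$ for an index $d>b$ not occurring in $x$. The case $a>0$ is symmetric.

Let $\Lambda$ be the quotient of $\tilde\Lambda$ by its center. A normalized section and a faithful character of the center give a 2-cocycle $\omega:\Lambda\times\Lambda\to\mathbb T$.

**Lemma 2.1.** *The group $\Lambda$ has trivial center and no proper subgroup of finite index. Hence it is ICC. If $\Lambda$ has a nonzero finite-dimensional projective unitary representation with cocycle $\omega^k$, then $3\mid k$ and the representation is trivial.*

*Proof.* A perfect group modulo its center is centerless, by Grün's lemma. A finite quotient of $\tilde\Lambda$ is a perfect finite 3-group, so it is trivial.

By the Jordan–Schur theorem, a locally finite subgroup of $U(d)$ is virtually abelian. A finite-dimensional unitary image of $\tilde\Lambda$ is therefore abelian, and hence trivial. An $\omega^k$-representation of $\Lambda$ lifts to a representation of $\tilde\Lambda$ in which the center acts by the $k$-th power of the chosen character. ∎

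### A countable bimodule

Let $D=\mathbb F_2[\Lambda]$, with augmentation ideal $D_0$. The space $\mathbb F_2^\Lambda$ of all functions is a $D$-bimodule containing $D$.

**Lemma 2.2.** *There is $f\in\mathbb F_2^\Lambda$ such that $X=D+fD$ has the following properties.*

(a) *$(h-1)X\subset D_0$ for all $h\in\Lambda$.*

(b) *If $r\in D$ and $fr\in D$, then $r=0$.*

(c) *Every nonzero $x\in X$ has finite stabilizer under left translation.*

*Proof.* For a finite subgroup $F<\Lambda$, the set of $s$ with $sFs^{-1}\cap F\ne1$ is a finite union of cosets of centralizers of infinite index. By B. H. Neumann's lemma, such a union is not the whole group. So we can choose finite subgroups $1\ne\Lambda_0<\Lambda_1<\cdots$ exhausting $\Lambda$, and elements $s_n\in\Lambda_{n+1}$, with
$$s_n\Lambda_ns_n^{-1}\cap\Lambda_n=1,\qquad|\Lambda_{n+1}|>|\Lambda_n|+|\Lambda_n|^2.$$
Let $f$ be the indicator function of $\bigcup_n\Lambda_ns_n$. Its restriction to $\Lambda\setminus\Lambda_m$ is left $\Lambda_m$-invariant, which gives (a).

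Let $x=d+fr$ with $d,r$ supported in $\Lambda_m$ and $r\ne0$. Put $k_n=|\operatorname{supp}x\cap\Lambda_n|$. The cosets $\Lambda_ns_nt$, for $t\in\Lambda_n$, are distinct and lie in $\Lambda_{n+1}\setminus\Lambda_n$. Thus
$$k_{n+1}=k_n+|\Lambda_n|\,|\operatorname{supp}r|\qquad(n\ge m).$$
This proves (b).

It also gives $0<k_{m+1}<|\Lambda_{m+1}|$, and $k_n\equiv k_{m+1}\pmod{|\Lambda_{m+1}|}$ for $n>m$. If $H$ stabilizes $x$, then $|H\cap\Lambda_n|$ is a power of 3 dividing $k_n$. It is therefore smaller than $|\Lambda_{m+1}|$, so $H$ is finite. For $0\neq x\in D$, (c) is clear. ∎

### A colored action

Given a structure $V$, form the direct sums
$$W=D_0^{(V)}\ \subset\ U=D^{(V)}\ \subset\ I=X^{(V)}.$$
Write $x[v]$ for $x\in X$ placed in coordinate $v$. The locally finite group $G=W\rtimes\Lambda$ acts on $I$ by $(w,h)i=w+h\cdot i$. Write $\bar g\in\Lambda$ for the image of $g\in G$.

By Lemma 2.2, the orbits are the cosets of $W$, and each point stabilizer maps isomorphically onto $\Lambda$. We will use the following facts.

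- **(G1)** $W$ acts freely on $I$. Point stabilizers in $G$ are infinite, and two distinct points have finite joint stabilizer. The group $G$ is ICC.
- **(G2)** For each $v$, only the identity of $G$ fixes $X[v]\setminus\{0\}$ pointwise.
- **(G3)** $G$ has no proper subgroup of finite index and no nontrivial finite-dimensional unitary representation.

Fact (G1) follows from Lemmas 2.1 and 2.2. For (G2), the kernel of $\Lambda\curvearrowright X$ is finite and normal, hence trivial. An element $g$ fixing $X[v]\setminus\{0\}$ thus has $\bar g=1$, and so $g=1$.

For (G3), each $h\in\Lambda$ has odd order, so $h-1=(h-1)^{2^k}$ for some $k\ge1$. Hence $D_0^2=D_0$ and $[\Lambda,W]=W$. So $\Lambda$ normally generates $G$, and Lemma 2.1 applies.

Fix $h_0\in\Lambda\setminus\{1\}$. Label the points of $I$ as follows; this is unambiguous by Lemma 2.2(b).

| Points | Label |
|---|---|
| $W$ | $1$ |
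| $U\setminus W$ | $2$ |
| $fr[v]+U$, where $0\ne r\in D$ | $(3,r,\chi(v,v))$ |
| $f[v]+fh_0[v']+U$, where $v\ne v'$ | $(4,\chi(v,v'))$ |
| all other points | $5$ |

Assign distinct positive reals to the countably many possible labels, independently of $V$. Each $i\in I$ then has a *color* $\lambda_i>0$, and colors are $G$-invariant.

An embedding $\sigma:V_1\to V$ induces a color-preserving linear injection $\sigma_*:I_1\to I$ and a compatible group embedding $\sigma_*:G_1\to G$. Throughout, a subscript 1 marks objects built from $V_1$.

### The factor

For $i\in I$, take the two-dimensional algebra generated by a self-adjoint $b_i$ with
$$b_i^2=1+\lambda_ib_i,$$
with the faithful state given by $\tau(b_i)=0$. Let $A$ be the tensor product of these algebras. Let $\gamma$ be the action of $G$ given by $\gamma_g(b_i)=b_{gi}$. Pull $\omega$ back to $G$ and set
$$M=M(V)=A\rtimes_\omega G,\qquad Q=\{u_g:g\in G\}'',\qquad C=\{u_w:w\in W\}''.$$
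Here $u_gu_h=\omega(g,h)u_{gh}$. The opposite algebra $M^{\mathrm{op}}$ is obtained by replacing $\omega$ with $\bar\omega$.

For finite $S\subset I$ put $b_S=\prod_{i\in S}b_i$. The elements $b_Su_g$ form an orthonormal basis of $L^2(M)$, so $M$ has density $|V|$. Since $G$ is locally finite, $M$ is hyperfinite. The algebra $C$ is abelian, and $Q$ is a II₁ factor.

The action $\gamma$ is free. Indeed, suppose $g\ne1$, $a\in A$ and $a(b_{gi}-b_i)=0$ for all $i$. By (G2) we can choose $i\ne gi$, both outside the countable support of $a$. Then $0=\|a(b_{gi}-b_i)\|_2^2=2\|a\|_2^2$. The restriction of $\gamma$ to $W$ is mixing. So $M$ and $A\rtimes W$ are II₁ factors.

Finally, define $\theta_\sigma(b_i)=b_{\sigma_*i}$ and $\theta_\sigma(u_g)=u_{\sigma_*g}$.

## 3. Rigidity of the colored action

**Proposition 3.1.** *Let $\phi:I_1\to I$ be a color-preserving injection. Suppose that for each $g\in G_1$ there is $h\in G$ with $\phi\circ g=h\circ\phi$. Then $\phi=h\circ\sigma_*$ for some $h\in G$ and some embedding $\sigma:V_1\to V$.*

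*Proof.* The colors give $\phi(0)\in W$. After a translation we may assume $\phi(0)=0$.

*Step 1: $\phi$ is additive.* Let $w\in W_1$ and $\phi\circ w=h\circ\phi$. Raising to a sufficiently large power of 3 leaves $w$ unchanged and moves $h$ into $W$. Hence
$$\phi(i+w)=\phi(i)+\phi(w)\qquad(i\in I_1,\ w\in W_1).\tag{3.1}$$

Consider the group of pairs $(g,h)\in\Lambda\times\Lambda$ with $\phi\circ g=h\circ\phi$. Its first projection is onto, because $\Lambda$ is the stabilizer of $0$. Its second projection is injective, because $\phi$ is injective and the action is faithful. So there are an infinite subgroup $H\le\Lambda$ and a surjective homomorphism $\pi:H\to\Lambda$ with
$$h\phi(i)=\phi(\pi(h)i)\qquad(h\in H).$$

By (3.1) and Lemma 2.2(a), the expression $(h-1)\phi(i)=\phi((\pi(h)-1)i)$ is additive in $i$. Thus $\phi(i+i')-\phi(i)-\phi(i')$ is fixed by $H$. It vanishes by Lemma 2.2(c).

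*Step 2.* Call an additive map $\psi:X\to X$ *equivariant* if $h\psi(x)=\psi(\pi(h)x)$ for all $h\in H$. We claim that an equivariant map with values in $D$ is zero.

The values of $\psi$ are invariant under $\ker\pi$. So for $t\in\Lambda$, the formula
$$\psi_t(x)(\pi(h))=\psi(x)(ht)$$
defines a map of left $\Lambda$-modules $\psi_t:X\to D$. Put $d=\psi_t(1)$. The module map $x\mapsto\psi_t(x)-xd$ vanishes on $D$. By Lemma 2.2(a) its values are $\Lambda$-fixed, so they are zero. Hence $fd=\psi_t(f)\in D$, which gives $d=0$ and $\psi_t=0$. Since $t$ was arbitrary, $\psi=0$.

*Step 3.* The colors give $\phi(U_1)\subset U$. For $v\in V_1$ and $0\ne r\in D$, they also give $\phi(fr[v])\in fr[\sigma(v,r)]+U$ for some $\sigma(v,r)\in V$. Comparing $r$, $r'$ and $r+r'$ shows that $\sigma(v,r)=\sigma(v)$ does not depend on $r$. Hence
$$\phi(x[v])\in x[\sigma v]+U\qquad(x\in X).$$
By Step 2, all coordinates of $\phi(x[v])$ other than $\sigma v$ vanish. Write $\phi(x[v])=\psi(x)[\sigma v]$. Then $\psi$ is equivariant and injective, and $\psi(x)-x\in D$.

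For $s\in\Lambda$, Step 2 applied to $x\mapsto\psi(xs)-\psi(x)s$ gives $\psi(xs)=\psi(x)s$. So the nonzero element $r=\psi(1)\in D$ satisfies $hr=r\pi(h)$. Thus $H$ permutes the finite set $\operatorname{supp}r$ by $t\mapsto ht\pi(h)^{-1}$.

Fix $t\in\operatorname{supp}r$. Its stabilizer $H_t$ has finite index in $H$, so $\pi(H_t)=\Lambda$. On $H_t$ we have $\pi(h)=t^{-1}ht$. Therefore $H_t=H=\Lambda$ and $\pi=\operatorname{Ad}t^{-1}$. Since $\Lambda$ is centerless, $t$ does not depend on $v$.

Step 2 applied to $x\mapsto\psi(x)-tx$ now gives $\phi(x[v])=tx[\sigma v]$. Injectivity of $\phi$ makes $\sigma$ injective, and the colors show that $\sigma$ preserves $\chi$. ∎

## 4. Intertwining

From now on, a *homomorphism* of von Neumann algebras is a normal $*$-homomorphism, not necessarily unital. Matrix algebras carry the unnormalized trace, and expectations act entrywise. A homomorphism $\theta$ is *equivalent* to $v^*\theta(\cdot)v$ whenever $vv^*=\theta(1)$. Relative commutants are taken in the corner cut out by $\theta(1)$.

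Let $N$ be tracial. An *intertwiner* between $\theta:P\to M_n(N)$ and $\psi:P\to M_m(N)$ is an element $v\in\theta(1)M_{n,m}(N)\psi(1)$ with $\theta(y)v=v\psi(y)$ for all $y\in P$. Its polar part is again an intertwiner.

For $B\subset N$, write $\theta\prec_NB$ if there is a nonzero intertwiner between $\theta$ and some $\psi:P\to M_m(B)$. If $P$ is a II₁ factor and $B$ is abelian, this is impossible.

Let $r(\theta,B)$ be the join of the left supports of all such intertwiners. It commutes with $\theta(P)$, and the cutdown of $\theta$ by its complement does not intertwine into $B$. If $r(\theta,B)=\theta(1)$, take a maximal family of intertwining partial isometries with orthogonal left supports. This gives a countable decomposition
$$\theta(y)=\sum_lv_l\psi_l(y)v_l^*,\qquad\sum_lv_lv_l^*=\theta(1),\qquad\psi_l:P\to M_{m_l}(B).\tag{4.1}$$
The sum converges in $\|\cdot\|_2$, uniformly on the unit ball of $P$.

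**Lemma 4.1** (Popa [P2, Theorem 2.1 and Corollary 2.3]). *Let $\mathcal G\subset\mathcal U(P)$ be a group generating $P$. Consider finitely many $\theta_l:P\to M_{n_l}(N)$ and $B_l\subset N$ with $\theta_l\not\prec_NB_l$. For any finite sets of columns $\mathcal X_l\subset N^{n_l}$,*
$$\inf_{u\in\mathcal G}\ \sum_l\sum_{x,y\in\mathcal X_l}\|E_{B_l}(x^*\theta_l(u)y)\|_2^2=0.$$

We recall the proof to show that it needs no separability. We may assume $x=\theta_l(1)x$ for $x\in\mathcal X_l$. Put $d_l=\sum_xxe_{B_l}x^*\in M_{n_l}(\langle N,e_{B_l}\rangle)$. The displayed sum equals $\sum_l\operatorname{Tr}(d_l\theta_l(u)d_l\theta_l(u)^*)$.

If the infimum is positive, the closed convex hull of the orbit of $(d_l)_l$ has a nonzero invariant element of least $L^2$-norm. For some $l$, a spectral projection then gives a nonzero $P$–$B_l$-subbimodule of $\theta_l(1)L^2(N)^{n_l}$ of finite right dimension. After cutting by a central projection of $B_l$, it has the form $qL^2(B_l)^m$. Its generators form an $L^2$-intertwiner, whose polar part shows $\theta_l\prec_NB_l$.

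Now return to $M=M(V)$. Let $\mathcal L_k$ be the closed span of the $b_Su_g$ with $|S|=k$. These spaces are mutually orthogonal $Q$-bimodules, and $\mathcal L_0=L^2(Q)$. The next two lemmas are versions of the mixing arguments in [P2].

**Lemma 4.2.** *Suppose $P$ contains a sequence of unitaries tending weakly to $0$. Let $x$, with entries in $M$, intertwine two homomorphisms $\psi,\psi'$ from $P$ to matrix algebras over $Q$.*

(a) *The entries of $x$ lie in $\mathcal L_0\oplus\mathcal L_1$.*

(b) *If $\psi$ or $\psi'$ takes values in matrices over $C$, the entries of $x$ lie in $Q$.*

*Proof.* For $z=\sum z_gu_g\in Q$ we have
$$E_Q(b_Tzb_S)=\sum_{g:\,gS=T}z_gu_g.$$
By (G1), the index set is finite if $|S|\ge2$, and it meets $W$ in a finite set if $|S|\ge1$.

Let $z_k,z_k'\in Q$ be bounded sequences with $z_k\to0$ weakly. Checking on basis vectors, we get $\langle z_k\xi z_k',\eta\rangle\to0$ for all $\xi,\eta\perp\mathcal L_0\oplus\mathcal L_1$. If $z_k\in C$, the same holds for all $\xi,\eta\perp\mathcal L_0$.

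In (b) we may assume, after taking adjoints, that $\psi$ takes values in matrices over $C$. In either case let $x'$ be the component of $x$ that should vanish. For unitaries $y_k\in P$ tending weakly to $0$,
$$\|x'\|_2^2=\langle\psi(y_k)x'\psi'(y_k)^*,x'\rangle\to0.\qquad∎$$

**Lemma 4.3.** *Let $P\subset\tilde P$ be diffuse and tracial, let $\theta:\tilde P\to M_n(M)$ be a homomorphism, and put $r=r(\theta|_P,C)$. Then $r$ commutes with $\theta(u)$ for every unitary $u\in\tilde P$ normalizing $P$.*

*If $r=\theta(1)$, then $\theta$ is equivalent to a homomorphism $\theta'$ with $\theta'(u)\in M_n(Q)$ for all such $u$. Moreover, $\theta'|_P$ has a decomposition (4.1) with $B=C$ and all $v_l$ over $Q$.*

*Proof.* If $v$ intertwines $\theta|_P$ and $\psi$, then $\theta(u)v$ intertwines $\theta|_P$ and $\psi\circ\operatorname{Ad}u^*$. This proves the first assertion.

Suppose $r=\theta(1)$ and take a decomposition (4.1). By Lemma 4.2(b), $v_l^*v_l\in M_{m_l}(Q)$. The traces of these projections sum to at most $n$. Since $Q$ is a II₁ factor, there are $w_l\in M_{m_l,n}(Q)$ with $w_lw_l^*=v_l^*v_l$ and with orthogonal right supports.

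Put $v=\sum v_lw_l$ and $\theta'=v^*\theta(\cdot)v$. Then $\theta'(y)=\sum w_l^*\psi_l(y)w_l$ for $y\in P$. Each $w_l\theta'(u)w_k^*$ intertwines $\psi_l$ and $\psi_k\circ\operatorname{Ad}u^*$, so it has entries in $Q$. Hence $\theta'(u)\in M_n(Q)$. ∎

The next proposition is the replacement for property (T).

**Proposition 4.4.** *If the image of $\theta:P\to M_n(M)$ has nonseparable relative commutant, then $\theta\prec_MA$ or $\theta\prec_MC$.*

*Proof.* For $Y\subset V$, let $I_Y$, $W_Y$, $G_Y=W_Y\rtimes\Lambda$ and $M(Y)\subset M$ be built from the coordinates in $Y$. If $Y$ is countable, $M(Y)$ is separable. Every element of $M$ lies in such an $M(Y)$.

Assume that neither intertwining holds. We first find a countable $Y$ and unitaries $y_k\in P$ with $\theta(y_k)\in M_n(M(Y))$, such that the entries $z_k$ of $\theta(y_k)$ in any fixed position satisfy
$$\|E_A(z_ku_g^*)\|_2\to0,\qquad\|E_C(b_Tz_kb_Su_h^*)\|_2\to0\tag{4.2}$$
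for all $g\in G_Y$, $h\in\Lambda$ and finite $S,T\subset I_Y$.

To do this, build increasing countable sets $Y_k$. Enumerate the countably many quantities in (4.2) associated with each of them. By Lemma 4.1, choose $y_k$ making the first $k$ quantities for each of $Y_1,\dots,Y_k$ smaller than $1/k$. Then choose $Y_{k+1}$ with $\theta(y_k)\in M_n(M(Y_{k+1}))$. Let $Y=\bigcup Y_k$.

Put $\Omega=I_Y$. We have $G=\bigsqcup_{w\in W_{V\setminus Y}}wG_Y$, and the corresponding translates $w\Omega$ are disjoint. Also, $G_Y$ has finite stabilizers on $I\setminus\Omega$. Indeed, if $g\in G_Y$ fixes $i\notin\Omega$, then $\bar g$ fixes the nonzero $I_{V\setminus Y}$-component of $i$, and $\bar g$ determines $g$.

We claim that, for every bounded sequence $z_k'\in M(Y)$,
$$\langle z_k\xi z_k',\eta\rangle\to0\qquad(\xi,\eta\perp L^2(M(Y))).\tag{4.3}$$
This orthogonal complement is the direct sum of two $M(Y)$-bimodules, which we treat separately.

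*The bimodule $L^2(A\rtimes_\omega G_Y)\ominus L^2(M(Y))$.* It is spanned by vectors $cx$, where $x\in M(Y)$ and $c\in A$ has trace zero and finite support outside $\Omega$. For two such elements $c,c'$ and $z\in M(Y)$,
$$E_{M(Y)}(c'^*zc)=\sum_{g\in G_Y}\tau(c'^*\gamma_g(c))\,E_A(zu_g^*)u_g.$$
Only finitely many of the scalar coefficients are nonzero, because the stabilizers are finite. So (4.2) gives (4.3) on this bimodule.

*The bimodule $L^2(A\rtimes_\omega G_Y)^\perp$.* It is spanned by vectors $acu_wx$. Here $0\ne w\in W_{V\setminus Y}$ and $x\in M(Y)$; the element $a\in A$ has finite support in $\Omega$; and $c\in A$ has finite support outside $\Omega\cup w\Omega$.

Take a second such vector $a'c'u_{w'}x'$. For $z\in M(Y)$, write $d=a'^*za=\sum_{g\in G_Y}d_gu_g$. Then
$$E_{M(Y)}(u_{w'}^*c'^*d\,c\,u_w)=\sum_{g\in G_Y:\ \bar g\cdot w=w'}\tau(c'^*\gamma_g(c))\,\tau(d_g)\,u_g.\tag{4.4}$$
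To see this, note that $w'^{-1}gw\in G_Y$ exactly when $\bar g\cdot w=w'$, and it then equals $g$. In that case $c'^*d_g\gamma_g(c)$ is supported outside $w'\Omega$, so after translation by $w'^{-1}$ its expectation is its trace. That trace factors, because $d_g$ is supported in $\Omega$ while $c'$ and $\gamma_g(c)$ are supported outside $\Omega$.

The squared 2-norm of (4.4) is at most
$$\|c\|^2\|c'\|^2\sum_{h\in\Lambda:\ h\cdot w=w'}\|E_C(a'^*za\,u_h^*)\|_2^2.\tag{4.5}$$
This is a finite sum by Lemma 2.2(c). For $z=z_k$ it tends to $0$ by (4.2). This proves (4.3).

If $x$ is in the relative commutant, then $x'=x-E_{M(Y)}(x)$ satisfies $\theta(y_k)x'\theta(y_k)^*=x'$. By (4.3), $x'=0$. So the relative commutant lies in the separable algebra $M_n(M(Y))$, a contradiction. ∎

## 5. The position of an embedding

Let $M_1$ be $M(V_1)$ or its opposite, with subalgebras $A_1,Q_1,C_1$.

Let $(L,B)$ be $(M,A)$ or $(Q,C)$. Then $L$ is a twisted crossed product of $B$ by $G$ or $\Lambda$, respectively. For a finite subset $F$ of that group, let $\Pi_F$ be the entrywise projection onto $\bigoplus_{g\in F}L^2(B)u_g$. Call a norm-bounded set of matrices over $L$ *$B$-tight* if $\|x-\Pi_Fx\|_2\to0$ uniformly on the set as $F$ increases.

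Singletons and bounded sets of matrices over $B$ are tight. Sums of tight sets are tight. So are products: use $\|\Pi_Fx\|\le|F|\,\|x\|$ and approximate $xy$ by $\Pi_F(x)\Pi_{F'}(y)$, choosing $F'$ after $F$. Consequently, a homomorphism with a decomposition (4.1) over $L$ maps the unit ball to a $B$-tight set.

**Lemma 5.1.** *If $\theta:M_1\to M_n(L)$ maps the unit ball of $A_1$ to a $B$-tight set, then $\theta|_{C_1}\not\prec_LB$.*

*Proof.* Suppose $v\ne0$ intertwines $\theta|_{C_1}$ and $\psi:C_1\to M_m(B)$. The elements
$$\theta(au_w)v=\theta(a)v\psi(u_w)\qquad(a\in\mathcal U(A_1),\ w\in W_1)$$
form a tight set, and all have 2-norm $\|v\|_2$. So their images under some $\Pi_F$ are bounded away from zero in 2-norm.

The unitaries $au_w$ form a group generating the II₁ factor $A_1\rtimes W_1$. By Lemma 4.1, the restriction of $\theta$ to this factor intertwines into the abelian algebra $B$. This is impossible. ∎

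**Proposition 5.2.** *Every homomorphism $\theta:M_1\to M_n(M)$ is equivalent to one with the following properties.*

(i) *$\theta(Q_1)\subset M_n(Q)$.*

(ii) *$E_Q(\theta(b_S))=0$ for every nonempty finite $S\subset I_1$.*

(iii) *Each $\theta(b_i)$ has entries in $\mathcal L_1$.*

*Proof.* Every nonzero homomorphic image of $A_1$ or $C_1$ is nonseparable. Indeed, such an image is isomorphic to the corner given by a nonzero projection $z$, and $z$ involves only a countable set $Y\subset V_1$. The vectors $b_iz$ with $i\notin I_Y$, respectively $u_wz$ with $w\in W_{V_1\setminus Y}$, are nonzero and orthogonal. These images are abelian, so Proposition 4.4 applies to every nonzero homomorphism defined on $A_1$ or $C_1$.

We first show that $\theta|_{A_1}\not\prec_MC$. Suppose otherwise. Since $A_1$ is regular, Lemma 4.3 shows that the nonzero projection $r(\theta|_{A_1},C)$ commutes with $\theta(M_1)$. Cut down by it and apply Lemma 4.3 again. We obtain a nonzero $\theta':M_1\to M_n(Q)$ that maps the unit ball of $A_1$ to a $C$-tight set.

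By Lemmas 5.1 and 4.2(b), $\theta'|_{C_1}\not\prec_MC$. Proposition 4.4 then gives a nonzero intertwiner $v$ from $\theta'|_{C_1}$ into $A$. So the set $\{\theta'(u_w)v:w\in W_1\}$ is $A$-tight.

On the other hand, if $z_k\in Q$ is bounded and weakly null, then $\|E_A(z_kx)\|_2\to0$ for every $x\in M$; it suffices to check this for $x=u_ga$. So for distinct $w_k\in W_1$ we get $\|\Pi_F(\theta'(u_{w_k})v)\|_2\to0$ for every finite $F\subset G$. Tightness forces $v=0$, a contradiction.

Apply Proposition 4.4 to the cutdown of $\theta|_{A_1}$ by the complement of $r(\theta|_{A_1},A)$. It follows that $r(\theta|_{A_1},A)=\theta(1)$. Hence $\theta$ maps the unit ball of $A_1$ to an $A$-tight set.

By Lemma 5.1, $\theta|_{C_1}\not\prec_MA$. The same use of Proposition 4.4 now gives $r(\theta|_{C_1},C)=\theta(1)$. The unitaries $u_g$ normalize $C_1$, so Lemma 4.3 yields (i). Passing to an equivalent homomorphism preserves tightness.

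For (ii), note that $E_Q\Pi_F$ has finite rank. By tightness, $E_Q\theta$ maps bounded subsets of $A_1$ to $\|\cdot\|_2$-precompact sets. Choose $w_k\in W_1$ with the sets $S+w_k$ distinct. Then
$$E_Q\theta(b_{S+w_k})=\theta(u_{w_k})\,E_Q\theta(b_S)\,\theta(u_{w_k})^*$$
tends to $0$ weakly, hence in 2-norm. Its 2-norm is constant, so (ii) holds.

Finally, $b_i$ commutes with $u_g$ for all $g$ in the infinite stabilizer of $i$. So Lemma 4.2(a) and (ii) give (iii). ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem B

Let $\theta\ne0$ be as in Proposition 5.2. Put $p=\theta(1)\in M_n(Q)$, let $t$ be its trace, and set $\mathcal H=pL^2(Q)^n$. Then $pL^2(M)^n=\bigoplus_S\mathcal Hb_S$, and
$$\langle\xi a,\eta a'\rangle=\langle\xi,\eta\rangle\,\tau(a'^*a)\qquad(\xi,\eta\in\mathcal H,\ a,a'\in A).$$

*Step 1: commuting projections.* For $i\in I_1$ and $j\in I$, let $T_{ij}$ be the compression to $\mathcal H$ of the self-adjoint operator $\xi\mapsto\theta(b_i)\xi b_j$. By (iii),
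$$\theta(b_i)\xi=\sum_j(T_{ij}\xi)b_j\qquad(\xi\in\mathcal H).\tag{6.1}$$
It follows that
$$\langle\theta(b_ib_{i'})\xi,\eta b_S\rangle=\sum_{j,k}\tau(b_jb_kb_S)\langle T_{ij}T_{i'k}\xi,\eta\rangle.$$
For $S=\emptyset$, $S=\{j\}$ and $S=\{j,k\}$ with $j\ne k$, the operators representing this form are, respectively,
$$\sum_jT_{ij}T_{i'j},\qquad\lambda_jT_{ij}T_{i'j},\qquad T_{ij}T_{i'k}+T_{ik}T_{i'j}.\tag{6.2}$$

Take $i=i'$. The relation $b_i^2=1+\lambda_ib_i$ gives
$$\sum_jT_{ij}^2=1,\qquad\lambda_jT_{ij}^2=\lambda_iT_{ij},\qquad T_{ij}T_{ik}+T_{ik}T_{ij}=0\quad(j\ne k).$$
Thus $T_{ij}=(\lambda_i/\lambda_j)e_{ij}$ for projections $e_{ij}$. Anticommuting projections are orthogonal. The first identity then shows that $\sum_je_{ij}=1$, and that $\lambda_i=\lambda_j$ whenever $e_{ij}\ne0$. In particular, $T_{ij}=e_{ij}$.

Now take $i\ne i'$. Since $b_i$ and $b_{i'}$ commute, the operators (6.2) are symmetric in $i,i'$. The second shows that $e_{ij}$ and $e_{i'j}$ commute. The first is zero by (ii), so $e_{ij}e_{i'j}=0$. The third gives
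$$e_{ij}e_{i'k}+e_{ik}e_{i'j}=e_{i'j}e_{ik}+e_{i'k}e_{ij}\qquad(j\ne k).$$
Multiplying on the left by $e_{ij}$ gives $e_{ij}e_{i'k}=e_{ij}e_{i'k}e_{ij}$, which is self-adjoint. Hence all the projections $e_{ij}$ commute.

*Step 2: joint eigenspaces.* Define unitaries on $\mathcal H$ by $L_g\xi=\theta(u_g)\xi$ for $g\in G_1$, and $R_h\xi=\xi u_h^*$ for $h\in G$. By the definition of $T_{ij}$,
$$L_ge_{ij}L_g^*=e_{gi,j},\qquad R_he_{ij}R_h^*=e_{i,hj}.$$

Fix $i\ne i'$. The projections $e=e_{ij}e_{i'k}$ with $j\ne k$ sum to $1$, and each has finite rank. To see the latter, let $m$ be the order of the joint stabilizer of $j$ and $k$. Then $\sum_hR_heR_h^*\le m$. If $p_1,\dots,p_n$ are the columns of $p$, the vectors $p_lu_h$ are the projections to $\mathcal H$ of an orthonormal basis of $L^2(Q)^n$. Therefore
$$\operatorname{rank}e=\sum_{l,h}\langle R_heR_h^*p_l,p_l\rangle\le mt.$$

It follows that $\mathcal H$ is a direct sum of nonzero finite-dimensional joint eigenspaces:
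$$\mathcal H=\bigoplus_{\phi\in\Phi}\mathcal H_\phi,\qquad\mathcal H_\phi=\bigcap_{i\in I_1}e_{i,\phi(i)}\mathcal H.$$
By Step 1, each $\phi\in\Phi$ is a color-preserving injection $I_1\to I$. Moreover,
$$L_g\mathcal H_\phi=\mathcal H_{\phi\circ g^{-1}},\qquad R_h\mathcal H_\phi=\mathcal H_{h\circ\phi}.$$

For a $G$-orbit $O\subset\Phi$, the projection onto $\bigoplus_{\phi\in O}\mathcal H_\phi$ commutes with the right action of $Q$. So it belongs to $pM_n(Q)p$. These projections have positive traces summing to $t$, and $G_1$ permutes them by unitary conjugation. This action has finite orbits, so it is trivial by (G3).

Every $\phi\in\Phi$ therefore satisfies the hypothesis of Proposition 3.1. So each $G$-orbit in $\Phi$ contains some $\sigma_*$.

*Step 3: conclusion.* If $\sigma_*\in\Phi$, then $g\mapsto L_gR_{\sigma_*g}$ is a projective representation of $G_1$ on the nonzero finite-dimensional space $\mathcal H_{\sigma_*}$. If $M_1=M(V_1)^{\mathrm{op}}$, its cocycle is $\omega^{-2}$, which contradicts Lemma 2.1. This proves part 3.

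If $M_1=M(V_1)$, it is an ordinary representation, and so it is trivial by (G3). Together with (6.1), this gives
$$\theta(x)\xi=\xi\,\theta_\sigma(x)\qquad(x\in M_1,\ \xi\in\mathcal H_{\sigma_*}).$$

Choose one $\sigma_*$ from each $G$-orbit, and an orthonormal basis of each corresponding space. Call all these vectors $\xi_l$. By (G2), the maps $h\circ\sigma_*$ are distinct for distinct $h$. So the vectors $\xi_lu_h^*$ form an orthonormal basis of $\mathcal H$.

Hence $\xi_l^*\xi_k=\delta_{lk}1$. The $\xi_l$ are therefore isometries in $M_{n,1}(Q)$, and $\sum_l\xi_l\xi_l^*=p$. Taking traces, there are exactly $t$ of them. They implement the equivalence in part 1.

For part 2, let $x$ intertwine $\theta_\sigma$ and $\theta_{\sigma'}$. Lemma 4.2(b), applied to $C_1$, gives $x=\sum x_hu_h\in Q$. The relations $b_{\sigma_*i}x=xb_{\sigma'_*i}$ show that $\sigma_*=h\circ\sigma'_*$ whenever $x_h\ne0$. Since $G$ acts trivially on $I/W$, this forces $\sigma=\sigma'$. Then $h=1$ by (G2). ∎

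### Proof of Theorem A

By the theorem of Vopěnka, Pultr and Hedrlín [VPH], every set carries a binary relation preserved by no self-map other than the identity. Let $\rho$ be such a relation on $\kappa$, and fix an injection $\iota:\Gamma\to\kappa$.

For $Z\subset\kappa$, consider the four relations on $\Gamma\times\kappa$ consisting of the following pairs:

- $((a,\xi),(a,\eta))$, for all $a,\xi,\eta$;
- $((a,\xi),(a,\eta))$, with $\xi\mathrel\rho\eta$;
- $((a,\iota(s)),(as,0))$, for $a,s\in\Gamma$;
- $((a,\xi),(a,\xi))$, with $\xi\in Z$.

Let $\chi$ record which of these relations hold. Call the resulting structure $V_Z$.

By the first two relations, an embedding $V_Z\to V_{Z'}$ has the form $(a,\xi)\mapsto(\beta(a),\xi)$. By the third, $\beta$ is a left translation. By the fourth, $Z=Z'$. Conversely, every left translation is an automorphism of $V_Z$.

Theorem B now gives parts 1–3 for $M_Z=M(V_Z)$. For the fundamental group, note that an isomorphism $M_Z\to M_Z^t$ is irreducible, so $t=1$.

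Part 4 follows from Proposition 4.4, since a II₁ factor cannot intertwine into $A$ or $C$. If $M_Z$ were a tensor product of two II₁ factors, both would be separable, which is impossible. ∎

**Remark 6.1.** Assume CH and $\kappa=\aleph_1$. A separable elementary subfactor of $M_Z$ is injective, so by Connes' theorem it is the separable hyperfinite factor $R$. For a nonprincipal ultrafilter $\mathcal V$ on $\mathbb N$, the ultrapowers $M_Z^{\mathcal V}$ and $R^{\mathcal V}$ are elementarily equivalent and saturated of density $\aleph_1$. They are therefore isomorphic, and $\mathcal F(M_Z^{\mathcal V})=\mathbb R_{>0}$. This is the argument of [FH].

## 7. Proof of Theorem C

Take any structure $V$ of cardinality $\kappa$, and keep the notation of §2. Let $J=G\times\Sigma$, with $G$ acting by left translation on the first coordinate. At the site $(g,s)$ place $M_2(\mathbb C)$ with the state of density $\operatorname{diag}(1,s)/(1+s)$.

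Let $\tilde A$ be the tensor product of $A$ and all these algebras. Set $\tilde N=\tilde A\rtimes_\omega G$, with its canonical state $\varphi$. Let $\mathcal A\subset\tilde A$ and $N\subset\tilde N$ be the centralizers of $\varphi$. Then
$$M\subset N=\mathcal A\rtimes_\omega G,$$
and $A$ is central in $\mathcal A$. The algebra $\mathcal A$ is generated by the centralizers of the finite tensor products. So $N$ is tracial and hyperfinite, of density $\kappa$.

*Step 1: Lemmas 4.2 and 4.3 hold with $N$ in place of $M$.* The $Q$-bimodule $L^2(N)\ominus L^2(M)$ is spanned by vectors $au_g$, where $a\in\mathcal A$ is finitely supported and $E_A(a)=0$. For two such elements $a,a'$, we have $\varphi(a'^*\gamma_g(a))=0$ unless the supports of $a'$ and $\gamma_g(a)$ meet in $J$. This happens for only finitely many $g$.

So this bimodule is handled in the proof of Lemma 4.2 exactly as $\mathcal L_k$ is for $k\ge2$. The conclusions of that lemma, with the same spaces $\mathcal L_0,\mathcal L_1\subset L^2(M)$, therefore hold for intertwiners over $N$. The proof of Lemma 4.3 is unchanged. In particular $Q'\cap N=\mathbb C$, and $N$ is a II₁ factor.

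*Step 2: $\Sigma\subset\mathcal F(N)$.* Say that $x\in\tilde N$ is *homogeneous of degree $s$* if $\varphi(xy)=s\varphi(yx)$ for all $y\in\tilde N$. A *monomial* is a finite elementary tensor of $b_i$'s and matrix units. Monomials are homogeneous with degrees in $\Sigma$, and every $s\in\Sigma$ is the degree of some matrix unit $v$.

Choose partial isometries $x_1,\dots,x_m\in N$ with $x_l^*x_l\le vv^*$ and $\sum x_lx_l^*=1$. The row $v_s=(x_1v,\dots,x_mv)$ satisfies $v_sv_s^*=1$. Hence
$$\alpha_s(x)=v_s^*xv_s$$
is an isomorphism from $N$ onto a corner of $M_m(N)$ of trace $1/s$.

*Step 3.* Suppose $\theta:P\to N$ satisfies $\alpha_s\theta\not\prec_NC$ for every $s\in\Sigma$. We claim that the relative commutant of $\theta(P)$ lies in $\mathcal A\rtimes_\omega G_Y$ for some countable $Y\subset V$.

Let $a,a'$ be monomials. If their degrees differ, then $E_C(a'^*\theta(y)au_h^*)=0$. If both have degree $s$, then
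$$a'^*\theta(y)a=(v_s^*a')^*\,\alpha_s\theta(y)\,(v_s^*a),$$
and the columns $v_s^*a$ and $v_s^*a'$ have entries in $N$.

So Lemma 4.1 and the recursion in Proposition 4.4 apply. They give countable sets $Y\subset V$ and $\Sigma_0\subset\Sigma$, and unitaries $y_k\in P$, with the following properties. Put $\Omega=I_Y\sqcup(G_Y\times\Sigma_0)$, and let $\tilde N_0$ be generated by the tensor factors in $\Omega$ and the $u_g$ with $g\in G_Y$. Then $z_k=\theta(y_k)$ lies in $\tilde N_0$, and
$$\|E_C(a'^*z_kau_h^*)\|_2\to0$$
for all $h\in\Lambda$ and all monomials $a,a'$ supported in $\Omega$.

The translates $w\Omega$, for $w\in W_{V\setminus Y}$, are still disjoint. The orthogonal complement of $L^2(\tilde A\rtimes_\omega G_Y)$ in $L^2(\tilde N,\varphi)$ is spanned by vectors $\xi=acu_wx$ as in Proposition 4.4, now with $a,c$ monomials and $x\in\tilde N_0$ homogeneous.

Formula (4.4) used only independence of disjoint tensor factors and $G$-invariance of the state. It therefore holds with $\varphi$ and $\tilde N_0$ in place of $\tau$ and $M(Y)$. For a second vector $\eta=a'c'u_{w'}x'$, we obtain
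$$\langle z_k\xi z_k^*,\eta\rangle=\varphi(x'^*q_kxz_k^*)=\deg(x'^*)\,\varphi(q_kxz_k^*x'^*),$$
where $q_k\in Q$ is the right side of (4.4) for $z=z_k$. By (4.5), $\|q_k\|_2\to0$, so these inner products tend to $0$.

Since $z_k\in N$, the maps $\xi\mapsto z_k\xi z_k^*$ are contractions. So the convergence holds on the whole orthogonal complement. If $y$ is in the relative commutant, then $y-E_{\mathcal A\rtimes_\omega G_Y}(y)$ lies in that complement and is fixed by these maps. It is therefore zero, which proves the claim.

*Step 4: conclusion.* Let $N_1$ be $N$ or $N^{\mathrm{op}}$, with corresponding subalgebras $\mathcal A_1,M_1,A_1,Q_1,C_1$. Suppose $N_1\cong N^t$. Then also $N_1\cong N^{1/t}$, so we may assume $t\le1$. Choose an isomorphism $\theta:N_1\to pNp$ with $p$ of trace $t$. Each $\alpha_s\theta$ is an isomorphism onto a corner of trace $t/s$.

No $\alpha_s\theta|_{A_1}$ intertwines into $C$. Otherwise, since $A_1$ is regular in $N_1$, Lemma 4.3 would conjugate the entire corner into matrices over $Q$. As $Q$ is a factor, this would give $N=Q$. Since $\mathcal A_1$ commutes with $A_1$, Step 3 now gives $\theta(\mathcal A_1)\subset\mathcal A\rtimes_\omega G_Y$ for some countable $Y$.

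Suppose that no $\alpha_s\theta|_{C_1}$ intertwines into $C$ either. Then Step 3 gives the same kind of inclusion for $\theta(C_1)$. Now $N_1$ is generated by $\mathcal A_1$, $C_1$ and countably many unitaries, and $N$ is generated by $pNp$ and finitely many elements. So $N=\mathcal A\rtimes_\omega G_Y$ for some countable $Y$, which is false.

Hence $\alpha_s\theta|_{C_1}\prec_NC$ for some $s\in\Sigma$. Since $Q_1$ is irreducible in $N_1$, Lemma 4.3 gives $r(\alpha_s\theta|_{C_1},C)=\alpha_s\theta(1)$. By the same lemma, $\alpha_s\theta$ is equivalent to some $\theta'$ with $\theta'(Q_1)\subset M_n(Q)$. Lemma 4.2(a), applied to the stabilizer of $i$, gives $\theta'(b_i)\in M_n(M)$ for every $i$.

Thus $\theta'$ restricts to an irreducible embedding $M_1\to M^{t/s}$. By Theorem B, the case $N_1=N^{\mathrm{op}}$ does not occur, and $t=s\in\Sigma$. ∎
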